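\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Gd}{\Gamma_{\mathrm{den}}}
\newcommand{\Gv}{\Gamma_{\mathrm{vol}}}
\newcommand{\Gs}{\Gamma_{\mathrm{sp}}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Existence of measured foliations on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Thurston's existence theorem for foliations endowed with a transverse density (a smooth, strictly positive transverse measure), a transverse volume form or a transverse symplectic form. On closed manifolds this $h$-principle holds whenever the codimension is at least two and the leaves have positive dimension different from two. It fails in codimension one and for two-dimensional leaves. As applications, we realize homology classes by Ruelle-Sullivan currents of smooth foliations, and we construct closed two-forms of constant rank.
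\end{abstract}

\maketitle

\noindent\textit{Mathematics Subject Classification} (2020). 57R30; 57R32; 58H05.\newline
\textit{Keywords:} transverse measures, foliations, Haefliger structures, $h$-principle.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the existence of geometric transverse measures. Extending Haefliger's approach to leaf spaces, Crainic and Mestre \cite{CM} describe the geometric measures on a differentiable stack as invariant sections of a transverse density bundle, and they attach to them closed currents of Ruelle-Sullivan type. Proper groupoids always have strictly positive transverse densities \cite[Prop.~5.1]{CM}. For foliations, which motivate the theory, having one is a strong condition. Two basic questions therefore arise. Which closed manifolds carry a foliation with a strictly positive transverse density? Which homology classes are represented by the resulting currents?

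Without the measure, the existence question was settled by Thurston \cite{Th}: in codimension $q\geq 2$, every \emph{formal} foliation is homotopic to a genuine one. A formal foliation is a Haefliger structure together with a bundle epimorphism from $TM$ onto its normal bundle. This notion makes sense for any pseudogroup $\Gamma$ of local diffeomorphisms of $\R^q$. We are interested in
\[ \Gd,\qquad \Gv,\qquad \Gs, \]
the pseudogroups preserving the Lebesgue density, the standard volume form and, for $q$ even, the standard symplectic form. On open manifolds the analogue of Thurston's theorem holds for every $\Gamma$, by Haefliger \cite{Ha}. On closed manifolds, the constructions in \cite{Th,EM3,Me} create spiralling leaves of Reeb type, and they do not preserve a transverse density. Our main result is the following (see Theorem \ref{main} for a relative version).

\begin{theorem}\label{intro-main}
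Let $\Gamma$ be $\Gd$, $\Gv$ or $\Gs$, and let $M$ be a closed manifold of dimension $q+k$, where $q\geq 2$, $k\geq 1$ and $k\neq 2$. Then every formal $\Gamma$-foliation of codimension $q$ on $M$ is homotopic to a genuine $\Gamma$-foliation.
\end{theorem}

The restrictions on the dimensions are exactly the right ones (Section \ref{sec-fail}):

\begin{theorem}\label{intro-fail}
For each of these pseudogroups, and each pair $(q,k)$ of positive integers with $q=1$ or $k=2$ (and $q$ even in the case of $\Gs$), the conclusion of Theorem \ref{intro-main} fails on some closed manifold of dimension $q+k$.
\end{theorem}

The failure for $q=1$ is elementary. For $k=2$ it comes from Connes' theorem on the average Euler characteristic, and it has no counterpart in Thurston's theorem.

A $\Gv$-foliation is the same thing as a closed, nowhere vanishing, pointwise decomposable $q$-form $\Omega$. If $M$ is oriented, its Ruelle-Sullivan current \cite{RS} is Poincar\'e dual to $[\Omega]$. Concerning the second question we will prove:

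\begin{theorem}\label{intro-RS}
Let $M$, $q$, $k$ be as in Theorem \ref{intro-main}, and let $\tau\subset TM$ be a $k$-plane field with trivial normal bundle. Let $a\in H^q(M;\R)$. Assume that $a$ is a real multiple of a rational class, or that $k<q$. Then the following are equivalent:
\begin{enumerate}
\item[1.] $a$ is the class of the transverse volume form of a foliation whose tangent plane field is homotopic to $\tau$.
\item[2.] $a\cup a=0$.
\end{enumerate}
\end{theorem}

For instance, on a closed parallelizable $n$-manifold, every real homology class of degree $3\leq k<n/2$ is the Ruelle-Sullivan class of a smooth foliation with a smooth, strictly positive transverse measure. Mu\~noz and P\'erez-Marco \cite{MP} represent real homology classes by immersed measured solenoids; here the representative is a foliation of the whole manifold. In the symplectic case, Theorem \ref{intro-main} is an $h$-principle for closed two-forms of constant rank (see Corollary \ref{cor-maps}).

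For one-dimensional leaves, existence theorems on closed manifolds are due to Gromov and Asimov for divergence-free vector fields \cite{Gr,As2}, and to McDuff for two-forms of maximal rank \cite{McD}. In that case the condition on the closed form is open, and convex integration applies. For $q,k\geq 2$ the condition is not open, and we know of no earlier general existence theorem on closed manifolds.

Let us describe the proof. As in \cite{EM3}, the wrinkling theorem of Eliashberg and Mishachev reduces everything to standard singularities. We turn these into products of a torus with a cancelling pair of critical points of a function of $k+1$ variables. The main work, in Section \ref{sec-model}, is to replace such a pair by critical sets of codimension two, inside an arbitrarily thin neighbourhood and with control of the homotopy class. Critical sets of codimension two can then be removed by adding a closed form. A reflection symmetry shows that the homotopy class of the Haefliger structure is unchanged. No theorem on the perfectness of diffeomorphism groups is used.

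Several steps adapt earlier ideas. Lemma \ref{rotate} is a local version of Asimov's passage from handles to round handles \cite{As1}, whose failure in dimension three \cite{Mo} parallels our exception $k=2$. The forms in Lemma \ref{dim2} are of the kind used in volume-preserving plugs \cite{Ku}, and the use of mirror images is familiar from Wilson's plugs \cite{Wi}. Lemma \ref{double} is a variant of Eliashberg's cusp-eliminating surgery (see \cite{EGM}).

\medskip
\noindent\textbf{Notation and conventions:} Everything is of class $C^\infty$. The codimension is $q$, the dimension of the leaves is $k$, and $n=q+k$. ``Near $A$'' means ``on some neighbourhood of $A$''. Homotopies of formal foliations and of frames are always \emph{compactly supported}, i.e., stationary outside a compact set. We write $V_2(\R^N)$ for the space of pairs of independent vectors in $\R^N$. Recall that $\pi_1V_2(\R^3)=\mathbb{Z}/2$ and $\pi_2V_2(\R^5)=0$.

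\section{Transverse densities and formal foliations}\label{sec-formal}

\subsection{Transverse densities as closed forms}
A \textbf{$\Gamma$-foliation} is given by local submersions to $\R^q$ which differ by elements of $\Gamma$. For a foliation with normal bundle $\nu$, the transverse density bundle of \cite{CM} is the density bundle of $\nu$. Thus $\Gd$-foliations are foliations with a strictly positive transverse density.

Let $\varpi$ denote the standard volume form or the standard symplectic form on $\R^q$. All our foliations will be produced by the following standard fact.

\begin{lemma}\label{forms}
Let $\phi:TM\to\R^q$ be fibrewise linear and surjective, and assume that the form $\phi^*\varpi$ is closed. Then the local submersions $f$ with $f^*\varpi=\phi^*\varpi$ define a $\Gv$-foliation, respectively a $\Gs$-foliation, tangent to $\ker\phi$.
\end{lemma}

\begin{proof}
The kernel of the closed form $\phi^*\varpi$ is $\ker\phi$. Hence $\ker\phi$ is involutive, and the form descends to a volume form, respectively a symplectic form, on the local leaf spaces. There it is locally isomorphic to $\varpi$.
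\end{proof}

\subsection{Formal foliations \`a la Haefliger}
A \textbf{$\Gamma$-structure} $\cH$ on $M$ is given, up to the usual equivalence of cocycles, by an open cover $\{U_i\}$, arbitrary smooth maps $f_i:U_i\to\R^q$, and a continuous cocycle $\gamma_{ij}$ with values in the \'etale groupoid of germs of $\Gamma$, such that $f_i=\gamma_{ij}\circ f_j$. The derivatives of the $\gamma_{ij}$ define the normal bundle $\nu_\cH$, and the $df_i$ define a bundle map $D\cH:TM\to\nu_\cH$. The $\Gamma$-foliations are the structures for which $D\cH$ is surjective. Structures pull back along all smooth maps. Conversely, every $\Gamma$-structure is the pull-back of a $\Gamma$-foliation on some manifold, its graph \cite{Ha}.

\begin{definition}
A \textbf{formal $\Gamma$-foliation} is a pair $(\cH,\phi)$ consisting of a $\Gamma$-structure and a bundle epimorphism $\phi:TM\to\nu_\cH$. It is \textbf{genuine} where $\phi=D\cH$. A \textbf{homotopy} is a $\Gamma$-structure on $M\times[0,1]$ together with a family of epimorphisms $\phi_t:TM\to\nu|_{M\times\{t\}}$.
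\end{definition}

The homotopy class of the plane field $\ker\phi$ is a homotopy invariant. For $\Gv$ and $\Gs$, so is the cohomology class of the closed form $\varpi_\cH$ given locally by $f_i^*\varpi$.

\begin{remark}\label{framed}
Call a $\Gamma$-structure \textbf{framed} if its normal bundle is trivialized. For example, a map $M\to\R^q$ defines a framed structure. A framed structure and an epimorphism $TM\to\R^q$ determine a formal foliation. To construct a homotopy between two such formal foliations, one can deform these two pieces of data independently.
\end{remark}

Here is the precise form of Theorem \ref{intro-main}. It will be proved in Section \ref{sec-wrinkles}.

\begin{theorem}\label{main}
Let $q\geq2$, $k\geq 1$, $k\neq2$, and let $\Gamma$ be any pseudogroup of local diffeomorphisms of $\R^q$ containing $\Gv$ or $\Gs$. On a $(q+k)$-manifold without boundary, every formal $\Gamma$-foliation which is genuine outside a compact set is homotopic, with compact support, to a genuine one.
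\end{theorem}

Applied to $M\setminus A$, with $M$ closed, this gives the $h$-principle relative to a closed subset $A$. Applied to $M\times\R$, it shows that formally homotopic $\Gamma$-foliations with $q,k\geq2$ on a closed manifold are concordant.

\section{Invariant foliations of codimension two}\label{sec-model}

\subsection{Problems and solutions}
Let $U$ be a manifold. We denote by $e$ the linear form on $\R\oplus TU$ given by the first projection. A \textbf{frame} on $U$ is a pair $\alpha=(\alpha_1,\alpha_2)$ of pointwise independent sections of $(\R\oplus TU)^*$.

\begin{definition}
A \textbf{problem} on $U$ is a pair $(h,\alpha)$, with $h:U\to\R$ a function and $\alpha$ a frame, such that $\alpha=(e,dh)$ outside a compact set. It is a \textbf{solution} if
\begin{equation}\label{sol}
\alpha_1\wedge\alpha_2=e\wedge dh+\sigma
\end{equation}
for a closed two-form $\sigma$ on $U$. Two problems are \textbf{equivalent} if their functions agree outside a compact set and their frames are homotopic. A problem is \textbf{solvable} if it is equivalent to a solution.
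\end{definition}

A solution defines a translation-invariant foliation of codimension two on $\R\times U$, with transverse area form (\ref{sol}). Three properties are immediate.
\begin{enumerate}
\item[1.] (Locality) Suppose that $\alpha=(e,dh)$ outside a compact subset of a disjoint union of open sets. If the restriction to each of these sets is solvable, then so is $(h,\alpha)$.
\item[2.] (Products) If $F$ is a closed manifold, the pull-back to $F\times U$ of a solvable problem on $U$ is solvable.
\item[3.] (Signs) Replacing $(h,\alpha_1,\alpha_2)$ by $(-h,\alpha_1,-\alpha_2)$ preserves solvability.
\end{enumerate}

\begin{example}[the problems $\cP(h,\vartheta)$]\label{ray}
Let $\vartheta$ be a nowhere vanishing one-form on $U$, and let $h$ be a function for which the set
\[ Z(h,\vartheta):=\{p\in U\ :\ d_ph\in\R_{\leq0}\,\vartheta_p\} \]
is compact. Consider one-forms $\eta$ which equal $dh$ outside a compact set and nowhere belong to the ray $\R_{\leq0}\,\vartheta$. The complement of this ray is star-shaped with respect to $\vartheta$. Hence $\eta=(1-\chi)dh+\chi\vartheta$ is such a form, for any compactly supported $\chi:U\to[0,1]$ equal to $1$ on $Z(h,\vartheta)$. Any two such forms $\eta_0,\eta_1$ are homotopic through such forms: deform $\eta_i$ linearly to $(1-\chi)\eta_i+\chi\vartheta$, with $\chi=1$ wherever they differ.

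We denote the problem $(h,(e,\eta))$ by $\cP(h,\vartheta)$. By the same argument, its equivalence class is unchanged by compactly supported changes of $h$. It can be represented with $\eta=dh$ outside any given neighbourhood of $Z(h,\vartheta)$. The change of signs above takes it to $\cP(-h,-\vartheta)$.
\end{example}

\subsection{The case of surfaces}

\begin{lemma}\label{dim2}
Every problem on an open two-dimensional disc is solvable.
\end{lemma}

\begin{proof}
Fix coordinates, with area form $dA$, and write $\alpha_1\wedge\alpha_2=e\wedge\eta+\gamma\,dA$. The pair $(\eta,\gamma)$ is a map to $\R^3\setminus\{0\}$, equal to $(dh,0)$ outside a compact set. By Hopf's theorem, such maps are classified up to compactly supported homotopy by their intersection number with the positive $\gamma$-axis.

We may assume that $h$ is a Morse function. Let $\gamma'$ be a compactly supported function which is non-zero at the critical points of $h$. The intersection number of $(dh,\gamma')$ is the sum of the indices $\pm1$ of $dh$ at those critical points where $\gamma'>0$. By a compactly supported change of $h$ we can create as many pairs consisting of a minimum and a saddle as we wish. So this sum can be made equal to any integer, and we can arrange that $(dh,\gamma')$ is homotopic to $(\eta,\gamma)$.

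The wedge product $V_2(\R^3)\to\Lambda^2\R^3\setminus\{0\}$ is a fibre bundle, so the homotopy lifts to a compactly supported homotopy of $\alpha$. Its end satisfies (\ref{sol}) with $\sigma=\gamma' dA$, which is closed for dimension reasons.
\end{proof}

\subsection{Cancelling pairs}

\begin{definition}
A \textbf{cancelling pair} of dimension $m\geq 2$ is a function
\[ h(z,x)=g(z)+Q(x),\qquad (z,x)\in\R\times\R^{m-1}, \]
where $Q$ is a non-degenerate quadratic form, $g(z)\to\pm\infty$ as $z\to\pm\infty$, and $g$ has exactly two critical points $z_-<z_+$, both non-degenerate. Its \textbf{segment} is
\[ J=Z(h,dz)=[z_-,z_+]\times\{0\}. \]
The pair is \textbf{definite} if $Q$ is. It is \textbf{solvable} if $\cP(h,dz)$ is solvable on every open neighbourhood of $J$.
\end{definition}

Only the germ along $J$ matters, and we use the same terminology for such germs. The change $(h,z)\mapsto(-h,-z)$ replaces $Q$ by $-Q$ and preserves solvability. The goal of this section is:

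\begin{theorem}\label{pairs}
Every cancelling pair of dimension $m\neq3$ is solvable.
\end{theorem}

The difficulty is that the two critical points cannot be cancelled within a thin neighbourhood of $J$. However, such a neighbourhood always has enough room to cancel them on a suitable subspace. Write $x=(u,v,w)$ and assume that
\begin{equation}\label{split}
Q(x)=|u|^2+|v|^2-|w|^2,\qquad u\in\R^d,\quad d\geq1,
\end{equation}
where the variables $v$ and $w$ may be absent. Consider the compact set
\[ K=\{u=0,\ w=0,\ z\geq z_-,\ h\leq g(z_-)\}\supset J. \]

\begin{lemma}[making room]\label{room}
For every open neighbourhood $U$ of $J$ there are an open neighbourhood $V$ of $K$ and an open embedding $\Psi:V\to U$ such that $h\circ\Psi=h$ and $\Psi$ is the identity near $J$.
\end{lemma}

\begin{proof}
Put $R=\sqrt{g(z_-)-g(z_+)}$. On $\{z>z_-\}$ replace $z$ by the increasing coordinate $\zeta\in(-R,\infty)$ with $g(z)=g(z_+)+\zeta^2$. This change extends to a homeomorphism at $z=z_-$. With $\xi=(\zeta,u,v)$ we have
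\[ h=g(z_+)+|\xi|^2-|w|^2,\qquad K=\{|\xi|\leq R,\ u=0,\ w=0\}. \]
Let $S$ be the unit sphere in $\xi$-space and $s_0=(-1,0,0)\in S$. Then $J$ is the radius $\{rs_0:0\leq r\leq R\}$ in $\{w=0\}$. Choose $r_0\in(0,R)$ and a neighbourhood $N$ of $s_0$ in $S$ such that $U$ contains the subsets $\{|\xi|\leq r_0\}$ and $\{rs: 0\leq r\leq R,\ s\in N\}$ of $\{w=0\}$.

The subsphere $S\cap\{u=0\}$ misses a point of $S$, and the complement of that point is a Euclidean space centred at $s_0$. A radial contraction, cut off near $s_0$ and near infinity, gives an isotopy $\psi_t$ of $S$ such that $\psi_0=\mathrm{id}$, all $\psi_t$ are the identity on a neighbourhood $N_0$ of $s_0$, and $\psi_1(S\cap\{u=0\})\subset N$. Choose $t(r)\in[0,1]$ equal to $0$ near $r=0$ and to $1$ for $r\geq r_0$, and set
\[ \Psi(rs,w)=(r\,\psi_{t(r)}(s),w). \]
This map preserves $|\xi|$ and $w$. For $R'>R$ close to $R$, the cap $\{|\xi|<R',\ \zeta\leq-R\}$ lies in the cone over $N_0$, where $\Psi$ is the identity. Hence $\Psi$ is an $h$-preserving diffeomorphism of $\{z>z_-,\ |\xi|<R'\}$. It is the identity at all points of this set close to the endpoint $(z_-,0)$ of $J$, so it extends by the identity to a small neighbourhood of that endpoint. The extension is a diffeomorphism of a neighbourhood of $K$, it is the identity near $J$, and $\Psi(K)\subset U$. Take $V=\Psi^{-1}(U)$.
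\end{proof}

If $\cP(h,dz)$ is represented with $\eta=dh$ outside a small neighbourhood of $J$, then $\Psi$ pulls it back to the problem $\cP(h,dz)$ on $V$. We may therefore work on $V$ instead of $U$.

\begin{lemma}[rotating a pair]\label{rotate}
For every open neighbourhood $V$ of $K$ there is a function $\tilde h$, equal to $h$ outside a compact subset of $V$, with the following properties.
\begin{enumerate}
\item[1.] $\tilde h$ is a smooth function of $(z,|u|^2,v,w)$.
\item[2.] $Z(\tilde h,dz)$ has a neighbourhood in $V\cap\{u\neq0\}$ of the form $S^{d-1}\times U_1$. The first projection is $u/|u|$, and the coordinates on $U_1$ are $O(d)$-invariant, the first of them being $z$.
\item[3.] On this neighbourhood $\tilde h$ is the pull-back of a cancelling pair of dimension $m-d+1$, with segment $J_1\subset U_1$, and $Z(\tilde h,dz)=S^{d-1}\times J_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
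Choose $\delta>0$ such that $V$ contains the compact set
\[ K_\delta=\{u=0,\ w=0,\ z\geq z_--\delta,\ h\leq g(z_-)+\delta\}. \]
Choose a function $\ell(z)$ and a number $0<\varepsilon<\delta/2$ with
\[ \ell'>0,\quad \ell<g(z_-)+\delta/2,\quad \ell(z_-)>g(z_-)+\varepsilon,\quad \ell(z_--\delta)<g(z_--\delta)-\varepsilon. \]
Let $\mu:\R\to\R$ satisfy $\mu(s)=0$ for $s\leq-\varepsilon$, $\mu(s)=s$ for $s\geq\varepsilon$, and $\mu''>0$ in between. For a large constant $C>1$ put
\begin{align*}
B&=\ell(z)-C|u|^2-C|w|^2,\\
\Delta&=h-B=g(z)-\ell(z)+(C+1)|u|^2+|v|^2+(C-1)|w|^2.
\end{align*}
Define $\tilde h=B+\mu(\Delta)$ for $z\geq z_--\delta$, and $\tilde h=h$ elsewhere. This is smooth because $\Delta>\varepsilon$ on $\{z=z_--\delta\}$, and it satisfies 1. It differs from $h$ only on the set $\{z\geq z_--\delta,\ \Delta\leq\varepsilon\}$. On that set $(z,0,v,0)\in K_\delta$ and $|u|^2+|w|^2=O(1/C)$. Hence it is a compact subset of $V$ for large $C$.

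We now compute $Z(\tilde h,dz)$. It has no points with $z\leq z_--\delta$. Elsewhere
\[ d\tilde h=\lambda\,dh+(1-\lambda)\,dB,\qquad\lambda=\mu'(\Delta)\in[0,1]. \]
At a point of $Z(\tilde h,dz)$ we have $\lambda g'+(1-\lambda)\ell'\leq0$, so $\lambda>0$ and $z\in[z_-,z_+]$. The derivatives in $v$ and $w$ then force $v=w=0$. If also $u=0$, we would get $\Delta\leq g(z_-)-\ell(z_-)<-\varepsilon$, hence $\lambda=0$. So $u\neq0$, and the derivative in $u$ gives
\[ \lambda=\lambda_0:=C/(C+1). \]
Equivalently $\Delta=\Delta_0$, where $\Delta_0\in(-\varepsilon,\varepsilon)$ is determined by $\mu'(\Delta_0)=\lambda_0$. Put $g_1=\lambda_0g+(1-\lambda_0)\ell$. For large $C$, the derivative $g_1'=\lambda_0(g'+\ell'/C)$ has exactly two zeros. They are simple and lie in $(z_-,z_+)$. We conclude that
\[ Z(\tilde h,dz)=\{v=0,\ w=0,\ \Delta=\Delta_0,\ g_1'(z)\leq0\}. \]

For $z\in[z_-,z_+]$ and $v=w=0$, the equation $\Delta=\Delta_0$ has exactly one solution $|u|>0$. Hence $(u/|u|,z,\Delta,v,w)$ are coordinates near $Z(\tilde h,dz)$. In these coordinates
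\[ \tilde h=g_1(z)+\big(\mu(\Delta)-\lambda_0\Delta\big)+\lambda_0|v|^2-2\lambda_0|w|^2. \]
The term in parentheses has a non-degenerate minimum at $\Delta_0$, so it is a constant plus the square of a new coordinate. This proves 2 and 3.
\end{proof}

\begin{corollary}\label{definite}
Definite cancelling pairs are solvable in all dimensions $m\geq2$.
\end{corollary}

\begin{proof}
We may assume that $Q$ is positive. Apply Lemmas \ref{room} and \ref{rotate} with $d=m-1$. By Example \ref{ray}, $\cP(h,dz)$ is equivalent to $\cP(\tilde h,dz)$. By locality, it remains to solve the product of $S^{m-2}$ with a problem on a two-dimensional disc. This is possible by Lemma \ref{dim2}.
\end{proof}

\subsection{Three variables and a circle}
Indefinite pairs of dimension three are not solvable (Remark \ref{unsolvable}). They become solvable after multiplication by a circle.

\begin{lemma}\label{circle}
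Let $(h,(e,\eta))$ be a problem on a three-manifold $U$, where $h$ is a Morse function and $\eta$ is a one-form on $U$. Then its pull-back to $S^1\times U$ is solvable.
\end{lemma}

\begin{proof}
Let $\theta$ be the coordinate on $S^1$, and let $\chi\geq0$ be a compactly supported function on $U$ equal to $1$ wherever $\eta\neq dh$. The linear homotopies from $\eta$ to $\eta+\chi\,d\theta$, and from there to $dh+\chi\,d\theta$, have no zeros. Hence our problem is equivalent to $\cP(h,d\theta)$. The set $Z(h,d\theta)$ is the product of $S^1$ with the critical set of $h$. By locality, and changing the signs of $h$ and $\theta$ if necessary, it suffices to treat $\cP(h,d\theta)$ over an arbitrarily small neighbourhood of a critical point of Morse index $0$ or $1$.

\emph{Index $0$.} Here $h=|x|^2$ near $0\in\R^3$, up to a constant. Let $b(x)$ be a bump function equal to $1$ near $0$, and replace $h$ by
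\[ h'=|x|^2+\delta\,b(x)\cos\theta. \]
For small $\delta>0$ its derivative in $x$ vanishes only at $x=0$. So $Z(h',d\theta)$ is the arc $\{x=0,\ 0\leq\theta\leq\pi\}$. Near this arc $h'$ is a definite cancelling pair with $z=\theta$, and Corollary \ref{definite} applies.

\emph{Index $1$.} In cylindrical coordinates $(r,\psi,s)$ we have $h=r^2-s^2$ on the cylinder $\{r<\varepsilon,\ |s|<\varepsilon\}$, up to a constant. Choose a function $p(s)$, equal to $-s^2$ near $s=\pm\varepsilon$, with exactly three critical points, all non-degenerate: two maxima and one minimum. Choose $c(s)$ equal to $-1$ near the maxima, and equal to $1$ near the minimum and near $s=\pm\varepsilon$. Using a cut-off function of $r$, we obtain a compactly supported modification $h'=h'(r,s)$ of $h$ such that
\[ h'=p(s)+c(s)r^2\quad\text{for small } r. \]
On the axis, $h'$ has exactly three critical points, and they are non-degenerate extrema. These are covered by the previous case. The remaining critical points form a compact subset of $S^1\times P$, where $P=\{0<r<\varepsilon,\ |s|<\varepsilon\}$. It remains to solve $\cP(h',d\theta)$ on $T^2\times P$, where $T^2$ has coordinates $(\theta,\psi)$.

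Regard $h'$ as a function on the square $\{|r|<\varepsilon,\ |s|<\varepsilon\}$, even in $r$. The total index of $dh'$ is that of $d(r^2-s^2)$, namely $-1$. The three extrema contribute $3$, and the two open halves of the square contribute equally. So the total index of $dh'$ in $P$ is $-2$. Since this number is even and $\pi_1V_2(\R^3)=\mathbb{Z}/2$, the frame $(e,dh')$ extends from the complement of a large closed disc in $P$ to a frame $\alpha'$ on $P$. By Lemma \ref{dim2}, the problem $(h',\alpha')$ is solvable, and hence so is its pull-back to $T^2\times P$.

Finally, represent $\cP(h',d\theta)$ on $T^2\times P$ by a $T^2$-invariant frame. In the basis $e,d\theta,d\psi,dr,ds$, this frame and the pull-back of $\alpha'$ are maps $P\to V_2(\R^5)$ which agree outside a compact disc. They are homotopic because $\pi_2V_2(\R^5)=0$. So the two problems are equivalent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}]
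For $m=2$ use Lemma \ref{dim2}. For $m\geq4$, the form $Q$ has at least three variables. After a change of sign it can therefore be written as in (\ref{split}) with $d=2$. By Lemmas \ref{room} and \ref{rotate}, it suffices to solve the product of $S^1$ with a cancelling pair of dimension $m-1$. For $m=4$ this is Lemma \ref{circle}. For $m>4$ it follows by induction on $m$.
\end{proof}

\section{From wrinkles to foliations}\label{sec-wrinkles}

\subsection{Wrinkles}
For a non-degenerate quadratic form $Q$ on $\R^k$, the standard wrinkle is the map
\[ W(y,z,x)=\big(y,\ z^3+3(|y|^2-1)z+Q(x)\big),\qquad (y,z,x)\in\R^{q-1}\times\R\times\R^k, \]
considered near the disc $D=\{|y|^2+z^2\leq1,\ x=0\}$. Its \textbf{regularized differential} is the epimorphism obtained from the Jacobian matrix by changing the entry $3(z^2+|y|^2-1)$, in an arbitrarily small neighbourhood of $D$, into a function which is positive on $\{x=0\}$.

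A map to $\R^q$ is \textbf{wrinkled} if it is a submersion outside finitely many disjoint embedded copies of $D$, near each of which it has the form $\kappa\circ W$ in suitable coordinates. Here $\kappa$ is a local diffeomorphism defined near $W(D)$. Such a map has a regularized differential. We use two known results.

\begin{theorem}[Gromov; see {\cite[Ch.~7]{EMbook}}]\label{gromov}
Let $\cF$ be a foliation on a manifold $E$, let $f:M\to E$ be a map, and let $\phi:TM\to f^*\nu_\cF$ be an epimorphism which is induced by $df$ near a closed set $A$. Let $L\subset M$ be a compact subpolyhedron of positive codimension. Then $(f,\phi)$ can be deformed, relative to $A$ and with an arbitrarily $C^0$-small change of $f$, into a pair for which $\phi$ is induced by $df$ near $A\cup L$.
\end{theorem}

\begin{theorem}[Eliashberg-Mishachev \cite{EM1}]\label{wrinkling}
Let $f:M\to\R^q$ be a map, and let $\phi:TM\to\R^q$ be an epimorphism equal to $df$ outside a compact set. Then there is a wrinkled map, equal to $f$ outside a compact set, whose regularized differential is homotopic to $\phi$ through epimorphisms, with compact support.
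\end{theorem}

Consider a formal foliation as in Theorem \ref{main}, and write its $\Gamma$-structure as the pull-back of a $\Gamma$-foliation by a map $f$. Triangulate $M$ so finely that $f$ takes each closed simplex into a foliation chart. Choose a finite subcomplex whose interior contains a compact set outside which the formal foliation is genuine. Apply Theorem \ref{gromov} to its $(n-1)$-skeleton, relative to the complement of the subcomplex. On each of its open $n$-simplices the $\Gamma$-structure is then still given by one map to $\R^q$, and Theorem \ref{wrinkling} applies.

Thus it suffices to prove Theorem \ref{main} for the formal foliation given by $\kappa\circ W$ and its regularized differential, on an arbitrary open neighbourhood of $D$. We call this formal foliation a \textbf{wrinkle}.

\subsection{Double folds along tori}
From now on $q\geq 2$ and $\Sigma=T^{q-1}$.

\begin{definition}\label{def-double}
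Let $h$ be a cancelling pair of dimension $k+1$, let $U$ be an open neighbourhood of its segment, and let $(h,(e,\eta))$ represent $\cP(h,dz)$ on $U$. Let $I$ be an open interval in which $h(U)$ is relatively compact, and let $\kappa:\Sigma\times I\to\R^q$ be a local diffeomorphism. The formal foliation on $\Sigma\times U$ given by the map $(y,p)\mapsto\kappa(y,h(p))$ and the epimorphism $d\kappa\circ(dy,\eta)$ is called a \textbf{double fold}.
\end{definition}

\begin{lemma}\label{double}
Every wrinkle is homotopic to a formal foliation which is genuine outside a compact subset of an open set on which it is a double fold.
\end{lemma}

\begin{proof}
\emph{Step 1: new coordinates.} Identify $\{x=0\}$ with $\R^q$. There is an embedding of $\Sigma$ in $\R^q$, inside any given neighbourhood of $D$, whose image coincides with $\{z=0\}$ near $D$. Indeed, take any embedded torus, flatten it near one point, and move and dilate it so that it meets the ball of radius $2$ in $\{z=0\}$. Then compress $\R^q$ radially into a ball of radius slightly larger than $1$, keeping a neighbourhood of $D$ fixed.

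Near $\Sigma\cap D$ we use $y$ as a coordinate on $\Sigma$. Choose $c:\Sigma\to\R$ equal to $|y|^2-1$ near $\Sigma\cap D$ and positive on $\Sigma\setminus D$, and put
\[ \widetilde W(y,z,x)=\big(y,\ z^3+3c(y)z+Q(x)\big)\in\Sigma\times\R,\qquad (y,z,x)\in\Sigma\times\R\times\R^k. \]
Near $D$ this map is identified with $W$. The restriction $W|_\Sigma$ is a two-sided immersion in $\R^q$, given by $y\mapsto(y,0)$ near $\Sigma\cap D$. Choose a transverse vector field $\mathbf n$ along it, equal to the last coordinate vector near $\Sigma\cap D$, and set $\kappa'(y,t)=W|_\Sigma(y)+t\,\mathbf n(y)$. Then $\kappa'$ is a local diffeomorphism near $\Sigma\times\{0\}$, and it is the identity near $W(D)$.

The maps $(W,x)$ and $(\kappa'\circ\widetilde W,x)$, with values in $\R^q\times\R^k$, agree on $\Sigma$ and near $D$. Both are local diffeomorphisms along $\Sigma\setminus D$. Define $\Phi$ to be $(W,x)^{-1}\circ(\kappa'\circ\widetilde W,x)$ near $\Sigma\setminus D$, using the local inverses for which $\Phi|_\Sigma$ is the identity, and to be the identity near $D$. This is a local diffeomorphism which is injective on the compact set $\Sigma\cup D$. Hence it is an embedding of a neighbourhood $N$ of this set, and $W\circ\Phi=\kappa'\circ\widetilde W$.

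On $N$, and in the target chart $\kappa\circ\kappa'$, our formal foliation is therefore given by $\widetilde W$ and an epimorphism $(dy,\eta)$ such that
\begin{equation}\label{vertical}
\text{on each fibre $\{y=\mathrm{const}\}$, the form $\eta$ avoids the ray $\R_{\leq0}\,dz$.}
\end{equation}
As in Example \ref{ray}, this condition and the data outside a compact set determine the formal foliation up to homotopy. So we are free to make small compactly supported changes of the last component of $\widetilde W$.

\emph{Step 2: removing the cusps.} Fix a bump function $b(x)$, equal to $1$ near $0$, with $\Sigma\times\{0\}\times\mathrm{supp}(b)\subset N$. For small $\varepsilon>0$ choose a function $c_\varepsilon\leq c$ on $\Sigma$ such that $c_\varepsilon=c$ where $c\leq-\varepsilon^2$, and $-\varepsilon^2\leq c_\varepsilon<0$ elsewhere. Choose $\chi(z)\in[0,1]$ equal to $1$ for $|z|\leq2\varepsilon$ and to $0$ for $|z|\geq3\varepsilon$, with $z\chi'(z)\leq0$. Replace the last component of $\widetilde W$ by
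\[ H=z^3+3cz+Q(x)-3\,b(x)\chi(z)(c-c_\varepsilon)z. \]
The added term and its derivative in $x$ are $O(\varepsilon)$, and this derivative vanishes on a fixed neighbourhood of $\{x=0\}$. So for small $\varepsilon$ the derivative of $H$ in $x$ vanishes only on $\{x=0\}$. There we have $\partial_zH\geq3(z^2+c_\varepsilon)$. Moreover, $H=z^3+3c_\varepsilon z+Q(x)$ near the compact set
\[ A=\{x=0,\ z^2\leq-c_\varepsilon(y)\}\subset N. \]
Thus $dH$ satisfies (\ref{vertical}) outside $A$, and we may take $\eta=dH$ outside a small neighbourhood of $A$.

Put $\rho=\sqrt{-c_\varepsilon}>0$. Use the coordinates $(y,z/\rho,x/\rho^{3/2})$ in the source and $(y,t/\rho^3)$ in the target. Near $A$ the map becomes $(y,z^3-3z+Q(x))$, the set $A$ becomes $\Sigma\times J$, and condition (\ref{vertical}) is preserved. After a last homotopy we may assume that $\eta$ is pulled back from a small neighbourhood $U$ of $J$. This is a double fold.
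\end{proof}

\subsection{Solutions as foliations}
Let $\varpi$ be the volume form if $\Gamma\supset\Gv$, and the symplectic form otherwise. Fix $\kappa:\Sigma\times I\to\R^q$ as in Definition \ref{def-double}, and let $t$ be the coordinate on $I$. We choose a splitting
\[ T(\Sigma\times I)=E\oplus\R X\oplus\R\partial_t,\qquad E\oplus\R X=\ker dt, \]
and denote by $X^*$ the one-form which is $1$ on $X$ and vanishes on $E$ and $\partial_t$.
\begin{itemize}
\item In the volume case, let $\theta_1,\dots,\theta_{q-1}$ be the angles on $\Sigma$, and let $\beta=d\theta_2\wedge\dots\wedge d\theta_{q-1}$ (so $\beta=1$ if $q=2$). Let $E$ be spanned by $\partial_{\theta_2},\dots,\partial_{\theta_{q-1}}$, and let $X$ be the multiple of $\partial_{\theta_1}$ for which $\kappa^*\varpi=X^*\wedge dt\wedge\beta$.
\item In the symplectic case, let $\beta=1$. Define $X$ by $i_X\kappa^*\varpi=dt$, and let $E$ be the symplectic orthogonal of $X$ and $\partial_t$. Then $\kappa^*\varpi=X^*\wedge dt+\varpi_E$, where $\varpi_E$ involves only the $E$-components.
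\end{itemize}

Let $(h,\alpha)$ be a problem on a manifold $U$ with $h(U)\subset I$, and put $\pi(y,p)=(y,h(p))$. A tangent vector to $\Sigma\times U$ at $(y,p)$ can be written as $(\xi+aX,\xi')$, with $\xi\in E_{\pi(y,p)}$, $a\in\R$ and $\xi'\in T_pU$. Define an epimorphism onto $\R^q$ by
\[ \phi_{h,\alpha}(\xi+aX,\xi')=d\kappa\big(\xi+\alpha_1(a,\xi')\,X+\alpha_2(a,\xi')\,\partial_t\big). \]
If $\alpha=(e,\eta)$ with $\eta$ a one-form on $U$, this is $d\kappa\circ(dy,\eta)$. Equivalent problems give homotopic epimorphisms: interpolate the functions linearly while deforming the frames.

\begin{lemma}\label{sol-fol}
If $(h,\alpha)$ is a solution, then $\phi_{h,\alpha}$ is the differential of a framed $\Gamma$-foliation on $\Sigma\times U$. On open sets where $\alpha=(e,dh)$, this is the framed foliation defined by the submersion $\kappa\circ\pi$.
\end{lemma}

\begin{proof}
By (\ref{sol}) and the formulas above,
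\[ \phi_{h,\alpha}^*\varpi=\pi^*\kappa^*\varpi+\sigma\wedge\beta. \]
This form is closed, so Lemma \ref{forms} applies, and $\phi_{h,\alpha}$ trivializes the normal bundle. Where $\alpha=(e,dh)$ we have $\phi_{h,\alpha}=d(\kappa\circ\pi)$.
\end{proof}

\begin{remark}[the range of the function]\label{range}
Suppose that $h(U)$ is relatively compact in $I$, and that $(h_1,\alpha)$ is a solution with $h_1=h$ outside a compact set. Then we may assume that $h_1(U)\subset I$. Indeed, let $\Lambda:\R\to I$ be an increasing diffeomorphism equal to the identity near the closure of $h(U)$. Put $b=\Lambda'\circ h_1$, and let $S$ be the automorphism of $(\R\oplus TU)^*$ which multiplies $e$ by $b$ and fixes $T^*U$. Then
\[ \big(\Lambda\circ h_1,\ (b^{-1}S\alpha_1,\ bS\alpha_2)\big) \]
is a solution with the same $\sigma$. Interpolating between $b$ and $1$ shows that it is equivalent to $(h_1,\alpha)$. Its frame is $(e,d(\Lambda\circ h_1))$ wherever $\alpha=(e,dh_1)$.
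\end{remark}

\subsection{The missing proof}
Theorem \ref{pairs} and Lemma \ref{sol-fol} replace a double fold by a foliation with the correct epimorphism. To obtain the correct $\Gamma$-structure as well, we use a solution together with its mirror image.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{double}, it suffices to deform a double fold, with compact support, into a genuine foliation. After changing the signs of $z$ and $t$ if necessary, we can write $Q$ as in (\ref{split}) with $d=1$. By Lemma \ref{room}, we may replace $U$ by a neighbourhood $V=V'\times(-\varepsilon,\varepsilon)$ of $K$, whose last coordinate is $u$.

Apply Lemma \ref{rotate}. Then $Z(\tilde h,dz)$ consists of the segments of two cancelling pairs of dimension $k+1\neq3$, exchanged by $u\mapsto-u$. Solve the one in $\{u>0\}$ by Theorem \ref{pairs}, and use the reflected solution in $\{u<0\}$. We obtain a solution $(h_1,\alpha)$ on $V$ which is equivalent to $\cP(h,dz)$. By Remark \ref{range} we may assume that $h_1(V)\subset I$.

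Let $\cH_0$ be the framed structure on $\Sigma\times V$ defined by $\kappa(y,h)$, and let $\cH_1$ be the framed foliation associated with $(h_1,\alpha)$. The differential $\phi_{h_1,\alpha}$ of $\cH_1$ is homotopic to the epimorphism of the double fold. By Remark \ref{framed}, it remains to show that $\cH_0$ and $\cH_1$ are homotopic as framed structures, with compact support.

Consider the folding map
\[ P:V\to V_+:=V'\times[0,\varepsilon^2),\qquad P(p,u)=(p,u^2). \]
The function $h$ is the pull-back of a smooth function on $V_+$. Likewise, $(h_1,\alpha)$ is the pull-back of a solution on $V_+$. Indeed, it is invariant under the reflection, and near $\{u=0\}$ we have $\alpha=(e,dh_1)$, with $h_1$ a smooth function of $(p,u^2)$ without critical points. Hence
\[ \cH_i=(\mathrm{id}_\Sigma\times P)^*\,\overline{\cH}_i\qquad(i=0,1), \]
where $\overline{\cH}_0$ and $\overline{\cH}_1$ are framed $\Gamma$-structures on $\Sigma\times V_+$. They agree outside $\Sigma\times C\times[0,s_0]$, for some compact $C\subset V'$ and some $s_0<\varepsilon^2$.

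Choose $s_1\in(s_0,\varepsilon^2)$ and a compactly supported function $\chi:V\to[0,1]$ equal to $1$ on $C\times\{u^2\leq s_1\}$. Put
\[ P_r(p,u)=\big(p,\ (1-r\chi)u^2+r\chi s_1\big),\qquad r\in[0,1]. \]
This is a compactly supported homotopy of $P=P_0$, and the image of $P_1$ misses $C\times[0,s_0]$. Pulling back gives compactly supported homotopies of framed structures
\[ \cH_0\ \sim\ (\mathrm{id}_\Sigma\times P_1)^*\,\overline{\cH}_0=(\mathrm{id}_\Sigma\times P_1)^*\,\overline{\cH}_1\ \sim\ \cH_1.\qedhere \]
\end{proof}

\section{Intermezzo: the exceptional dimensions}\label{sec-fail}

We now prove Theorem \ref{intro-fail}. An orientation of the normal bundle propagates along homotopies and turns a transverse density into a transverse volume form. Also, $\Gs\subset\Gv$. So in all three cases we can work with the transverse volume form $\Omega_\cH$.

\subsection{The case of codimension one}
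On $T^{k+1}$ take the structure defined by a constant map to $\R$, and $\phi=d\theta_1$. A homotopic genuine foliation would be defined by a nowhere vanishing exact one-form. No such form exists on a closed manifold.

\subsection{The case of two-dimensional leaves}
We use the following theorem of Connes \cite{Co} (see also \cite{Ca}). Let $\cF$ be an oriented two-dimensional foliation of a closed manifold, and let $C$ be the Ruelle-Sullivan current of a transverse invariant measure. If the Euler class satisfies $\langle \mathrm{eu}(T\cF),[C]\rangle>0$, then some leaf of $\cF$ is a sphere.

Let $S$ be a closed oriented surface of genus $g\geq2$, and let $M=S\times T^q$, where $T^q=\R^q/\mathbb{Z}^q$. For a formal foliation $(\cH,\phi)$ on $M$, orient $\ker\phi$ by means of the orientations of $M$ and $\nu_\cH$. The number
\[ \chi(\cH,\phi)=\int_M \mathrm{eu}(\ker\phi)\cup[\Omega_\cH] \]
is a homotopy invariant. For a genuine foliation it equals $\langle \mathrm{eu}(T\cF),[C]\rangle$.

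Let $\cH$ be defined by the projection $M\to T^q$; it is a $\Gamma$-structure for each of our pseudogroups. Let $\phi$ be the differential of the projection followed by a reflection of $\R^q$. Then $\ker\phi$ is $TS$ with the opposite orientation, so $\chi(\cH,\phi)=2g-2>0$. A homotopic genuine foliation $\cF$ would have a spherical leaf $L$, and $\langle \mathrm{eu}(T\cF),[L]\rangle=2$. This is impossible because $\pi_2(M)=0$. The proof of Theorem \ref{intro-fail} is complete.

\begin{remark}\label{unsolvable}
Section \ref{sec-wrinkles} uses the hypothesis $k\neq2$ only through Theorem \ref{pairs}. Definite pairs are solvable, and all indefinite pairs of dimension three have the same germ up to coordinate changes and affine changes of $h$. Hence the latter are not solvable. We do not determine which formal foliations with $k=2$ are homotopic to genuine ones.
\end{remark}

\section{Some consequences: (Ruelle-Sullivan) currents and forms of constant rank}

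In this section $M$ is closed, of dimension $n=q+k$, with $q\geq2$, $k\geq1$ and $k\neq2$.

\begin{corollary}\label{cor-maps}
Let $N$ be a $q$-manifold with a volume form, respectively a symplectic form, $\varpi_N$. Let $f:M\to N$ be a map, and let $\phi:TM\to f^*TN$ be an epimorphism. Then $f^*\varpi_N$ is cohomologous to a closed, nowhere vanishing, decomposable $q$-form, respectively to a closed two-form of constant rank $q$, whose kernel is homotopic to $\ker\phi$.
\end{corollary}

\begin{proof}
The standard charts of $(N,\varpi_N)$, composed with $f$, define a $\Gv$-structure, respectively a $\Gs$-structure, with normal bundle $f^*TN$. Apply Theorem \ref{main}.
\end{proof}

Taking $f$ constant, we see that every $k$-plane field with trivial normal bundle is homotopic to the kernel of an \emph{exact} form of this kind. For example, $S^7$ carries foliations with a transverse volume form in codimensions $2$, $3$, $4$ and $6$, and closed two-forms of constant rank $2$, $4$ and $6$.

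To realize more general classes we need framed structures of prescribed volume. Their existence is well known; here is an explicit construction.

\begin{lemma}\label{bubble}
For every $\lambda\in\R$ there is a framed $\Gv$-structure $\cH_\lambda$ on $S^q=\R^q\cup\{\infty\}$ which, on $\{|x|>3\}\cup\{\infty\}$, is the one defined by the constant map $0$, and which satisfies $\int_{S^q}\varpi_{\cH_\lambda}=\lambda$.
\end{lemma}

\begin{proof}
For $c\geq0$, the map $\gamma_c(x)=(|x|^q+c)^{1/q}x/|x|$ is a volume-preserving embedding of $\R^q\setminus\{0\}$. Use the identity map on $\{|x|<2\}$ and the map $\chi\gamma_c$ on $\{|x|>1\}\cup\{\infty\}$, where $\chi=1$ for $|x|\leq2$ and $\chi=0$ for $|x|\geq3$. The transition map is $\gamma_c$. Since $\gamma_c$ deforms to $\gamma_0=\mathrm{id}$, the framing on the second chart extends to $S^q$, after shrinking that chart. By Stokes' formula, the total volume is $-c$ times the volume of the unit ball. Pulling back by a reflection gives the positive values.
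\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-RS}]
A decomposable form has square zero, so 1 implies 2.

For the converse we use a theorem of Serre \cite[Ch.~V]{Se}: if a class in $H^q(M;\mathbb{Z})$ has square zero, then some non-zero multiple of it is the pull-back of the generator $\iota\in H^q(S^q;\mathbb{Z})$ by a map $M\to S^q$. Under either hypothesis of the theorem, condition 2 therefore allows us to write
\[ a=\lambda_1f_1^*\iota+\dots+\lambda_rf_r^*\iota,\qquad f_i:M\to S^q,\quad\lambda_i\in\R, \]
where either $r=1$ or $n<2q$. If $n<2q$, cellular approximation deforms $(f_1,\dots,f_r)$ into the wedge of the spheres at $\infty$. So in both cases we may assume that the $f_i$ are smooth and that the compact sets $f_i^{-1}\{|x|\leq3\}$ are pairwise disjoint.

Outside the $i$-th of these sets, $f_i^*\cH_{\lambda_i}$ is the constant framed structure. Hence these pull-backs glue to a framed $\Gv$-structure $\cH$ on $M$ with $[\varpi_\cH]=a$. Choose an epimorphism $\phi:TM\to\R^q$ with kernel $\tau$. Theorem \ref{main}, applied to $(\cH,\phi)$, gives the required foliation.
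\end{proof}

\end{document}
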